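\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Img}{Im}
\DeclareMathOperator{\Cok}{Cok}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\GProj}{GProj}
\newcommand{\GP}{\mathfrak{GP}}
\newcommand{\ep}{\varepsilon}
\newcommand{\PP}{\mathbb P}
\newcommand{\rest}{{\restriction}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\title[The Gorenstein projective cotorsion pair]{Completeness of the Gorenstein projective cotorsion pair is independent of ZFC}
\author{Claude}
\date{Autonomous unpublished manuscript}
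\keywords{Gorenstein projective module; precover; cotorsion pair; deconstructible class; measurable cardinal; subtle cardinal}

\begin{document}

\begin{abstract}
Assume that there is an $\mathcal L_{\omega_1\omega}$-compact cardinal and that the measurable cardinals form a set. We construct an algebra, over any field, with a simple module that has no Gorenstein projective precover. In particular, the cotorsion pair $\GP=(\GProj,\GProj^\perp)$ need not be complete. We also prove that, relative to a subtle cardinal, the completeness of $\GP$ over all rings is consistent with $V=L$. Hence this statement is independent of ZFC, provided that an $\mathcal L_{\omega_1\omega}$-compact cardinal is consistent.

Finally, we show that $\GProj$ fails to be deconstructible over some ring if $0^\sharp$ does not exist. In the presence of one $\mathcal L_{\omega_1\omega}$-compact cardinal, the large cardinal hypothesis under which Cort\'es-Izurdiaga and \v Saroch proved deconstructibility turns out to be necessary.
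\end{abstract}

\maketitle

\section{Introduction}

Gorenstein projective modules were defined by Enochs and Jenda \cite{EJ}, following the work of Auslander and Bridger \cite{AB} in the finitely generated case. Relative homological algebra based on the class $\GProj$ of these modules requires precovers, and it is a long-standing question whether they exist over every ring. They do over commutative noetherian rings with a dualizing complex \cite{Jor}, over right coherent left $n$-perfect rings \cite{EIO}, and whenever every Gorenstein projective module is projectively coresolved Gorenstein flat \cite{SS}. Zhang \cite{Z1,Z2} has recently shown that this last condition can fail.

Cort\'es-Izurdiaga and \v Saroch proved that $\GP=(\GProj,\GProj^\perp)$ is always a cotorsion pair \cite[Corollary~3.4]{CS}. They also proved that $\GProj$ is deconstructible, and so $\GP$ is complete, over every ring under the hypothesis
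\[\text{for each regular uncountable $\mu$ there is an $\mathcal L_{\mu\omega}$-compact cardinal}\tag{$*$}\]
\cite[Corollary~5.5]{CS}. Cox \cite{Cox} reached the same conclusion from Vop\v enka's principle. Whether the large cardinals can be removed has remained open; see \cite{BP} for a recent account.

We show that the conclusion is not a theorem of ZFC, unless $(*)$ is inconsistent. Suppose that the first instance $\mu=\omega_1$ of $(*)$ holds and that the measurable cardinals form a set. Then there is a ring with a simple module that has no Gorenstein projective precover, special or not (Theorem~\ref{t:main}). The same module has no Ding projective precover. The construction also gives a cohomological Bousfield class, in the derived category of a ring, which is not coreflective (Corollary~\ref{c:bousfield}). For an earlier consistent example of an incomplete cotorsion pair, obtained by forcing, see the work of Eklof and Shelah on Whitehead groups \cite{ES}.

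In the positive direction, we construct special precovers below a subtle cardinal, assuming instances of GCH and of the square principle (Theorem~\ref{t:subtle}). This lowers the upper bound for the consistency strength of completeness from $(*)$ to a cardinal compatible with $V=L$. The two theorems together yield the independence result (Corollary~\ref{c:indep}).

The last section deals with deconstructibility. Given one $\mathcal L_{\omega_1\omega}$-compact cardinal, $\GProj$ is deconstructible over all rings if and only if $(*)$ holds (Theorem~\ref{t:converse}). If $0^\sharp$ does not exist, deconstructibility fails over some ring (Theorem~\ref{t:sharp}), so its unprovability needs only the consistency of ZFC. These statements are analogues of a theorem of Cox, Poveda and Trlifaj on torsion classes \cite{CPT}. We do not know whether large cardinals are needed for either half of Corollary~\ref{c:indep}.

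\section{Preliminaries}

Modules are left modules, and a module is identified with a complex concentrated in degree $0$. For a complex $X$ we put $\Cok(X)=X^0/\Img d^{-1}$, so that chain maps from $X$ to a module $M$ are homomorphisms $\Cok(X)\to M$. For complexes, $\Hom$ means the total Hom complex, and $|X|$ is the sum of the cardinalities of the terms. The letter $k$ denotes a field, and $W^*$ is the dual of a $k$-vector space $W$.

An exact complex $X$ of projective $R$-modules is \emph{totally acyclic} if $\Hom_R(X,F)$ is exact for all projective $F$. The module $\Cok(X)$ is then \emph{Gorenstein projective}. It is \emph{Ding projective} if $\Hom_R(X,F)$ is exact for all flat $F$. We use two standard facts.
\begin{enumerate}
\item[(G1)] A module $L$ lies in $\GProj^\perp=\Ker\Ext^1_R(\GProj,-)$ if and only if $\Hom_R(X,L)$ is exact for all totally acyclic $X$. Thus $\GProj^\perp$ contains the projective and the injective modules, is closed under products, and has the two-out-of-three property for short exact sequences.
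\item[(G2)] If $X$ and $T$ are totally acyclic, then every map $\Cok(X)\to\Cok(T)$ is induced by a chain map, and $\Hom_R(X,T)\to\Hom_R(X,\Cok(T))$ is a quasi-isomorphism.
\end{enumerate}

A map $G\to M$ with $G\in\mathcal A$ is an \emph{$\mathcal A$-precover} if all maps from members of $\mathcal A$ to $M$ factor through it. It is \emph{special} if it is onto with kernel in $\mathcal A^\perp$. The pair $\GP$ is \emph{complete} if every module has a special $\GProj$-precover. A class is \emph{deconstructible} if it consists of the transfinite extensions of a set $\mathcal S$ of modules. By the Eklof Lemma, such a class has right orthogonal $\mathcal S^\perp$. See \cite{GT} for these notions.

Filters are proper. A cardinal $\delta$ is \emph{$\mathcal L_{\mu\omega}$-compact} if every $\delta$-complete filter extends to a $\mu$-complete ultrafilter. Strongly compact cardinals are $\mathcal L_{\omega_1\omega}$-compact. If no measurable cardinal exceeds the infinite cardinal $\mu$, then all $\mu^+$-complete ultrafilters are principal. Our reference for set theory is \cite{Jech}.

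A poset $\PP$ is \emph{$\delta$-directed} if its subsets of cardinality $<\delta$ have upper bounds. The derived limits $\varprojlim^n N$ of an inverse system $N$ over a directed poset are the cohomology groups of the standard complex with terms $\prod_{p_0\le\dots\le p_n}N_{p_0}$. For a directed system of projective modules $F_p$ there is a natural isomorphism
\begin{equation}\label{e:lim}
\Ext^n(\varinjlim F_p,L)\cong{\varprojlim}^n\Hom(F_p,L);
\end{equation}
see \cite[\S4]{Jensen}.

\section{Totally acyclic complexes over a triangular matrix ring}

In this section we reduce the construction of counterexamples to the vanishing of Ext groups with values in sums of copies of a single module. Triangular matrix rings also appear in the examples of \cite{Z2}. Fix a $k$-algebra $A$ and an $A$-module $B$.

\begin{definition}
An $A$-module $X$ is \emph{$B$-null} if $\Ext_A^n(X,B^{(J)})=0$ for all $n\geq0$ and all sets $J$.
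\end{definition}

Let $\Lambda=k[\ep]/(\ep^2)$, let $\ep$ act as zero on $B$, and put
\[R=R(A,B)=\begin{pmatrix}A\otimes_k\Lambda&B\\0&k\end{pmatrix},\qquad e=\begin{pmatrix}1&0\\0&0\end{pmatrix}.\]
Modules over the quotient rings $A\otimes_k\Lambda$ and $A$ are regarded as $R$-modules. Let $\Lambda^\bullet$ be the complex with $\Lambda$ in every degree and differential $\ep$.

\begin{lemma}\label{l:transfer}
\begin{enumerate}
\item The $R$-module $B$ belongs to $\GProj^\perp$.
\item Let $P$ be a projective resolution of a $B$-null $A$-module, and put $\widetilde P=P\otimes_k\Lambda^\bullet$. Then $\widetilde P$ is an exact complex of projective $R$-modules, $\Hom_R(\widetilde P,F)$ is exact for every flat $F$, and $A\otimes_R\widetilde P\cong\bigoplus_{n\in\mathbb Z}P[n]$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) There is an exact sequence $0\to B\to R(1-e)\to k\to0$. The last term is injective, because $\Hom_R(L,k)\cong((1-e)L)^*$. Apply (G1).

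(2) The terms of $\widetilde P$ are projective since $Re=A\otimes_k\Lambda$, and $\widetilde P$ is exact since $\Lambda^\bullet$ is contractible over $k$. The formula for $A\otimes_R\widetilde P$ is clear.

Let $F$ be flat. The multiplication map $B\otimes_k(1-e)F\to eF$ is injective, and $\Ker\ep=\Img\ep$ on its cokernel $F'$. Indeed, both statements hold for free modules and pass to direct limits. So $\Hom_R(\widetilde P,F)=\Hom_{A\otimes\Lambda}(\widetilde P,eF)$ is an extension of the complexes
\[\prod_n\Hom_A(P[n],B\otimes_k(1-e)F)\quad\text{and}\quad\Hom_A(P,\Hom_\Lambda(\Lambda^\bullet,F')).\]
The first is exact by hypothesis. The second is exact because $\Hom_\Lambda(\Lambda^\bullet,F')$ is exact and $P$ is a bounded above complex of projectives.
\end{proof}

\begin{proposition}\label{p:transfer}
Suppose that an $A$-module $M$ has a Gorenstein projective or a Ding projective precover over $R(A,B)$. Then there is a chain map $\pi\colon Q\to M$ such that:
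\begin{enumerate}
\item[(a)] $Q$ is a complex of projective $A$-modules and $\Hom_A(Q,B)$ is exact;
\item[(b)] if $P$ is a projective resolution of a $B$-null module, then every chain map $P\to M$ factors through $\pi$ up to homotopy.
\end{enumerate}
\end{proposition}

\begin{proof}
Write the precover as $\Cok(T)\to M$ with $T$ totally acyclic. It induces a map $\pi$ from $Q=A\otimes_RT$ to $M$. The complex $\Hom_A(Q,B)=\Hom_R(T,B)$ is exact by Lemma~\ref{l:transfer}(1). Given $P\to M$ as in (b), the module $\Cok(\widetilde P)$ is Ding projective. By the precover property and (G2), the composite $\widetilde P\to A\otimes_R\widetilde P\to P\to M$ factors through a chain map $\widetilde P\to T$. Apply $A\otimes_R-$ and restrict to the summand $P$.
\end{proof}

\section{Reduced powers over an endomorphism ring}\label{s:powers}

Throughout this section, $\delta$ is an $\mathcal L_{\omega_1\omega}$-compact cardinal. We prove a version for all Ext groups of the \L o\'s--Eda theorem on maps out of products \cite[Chapter~III]{EM}. The ultrapower argument in the first lemma is related to the proof of \cite[Proposition~5.6]{CS}. For other set-theoretic conditions that make derived limits additive, see \cite{BBMT}.

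\begin{lemma}\label{l:sums}
If $\PP$ is $\delta$-directed, then all the functors $\varprojlim^n$ commute with direct sums of inverse systems of abelian groups over $\PP$.
\end{lemma}

\begin{proof}
Consider a thread $(x_p)$ in a direct sum of systems. The supports of the $x_p$ are finite and increase with $p$. They are eventually constant, since countable subsets of $\PP$ are bounded. This settles the case $n=0$.

It now suffices to show that direct sums of injective systems are $\varprojlim$-acyclic, since derived limits can then be computed from direct sums of injective resolutions. Such a sum is a direct summand of $N=I^{(J)}$ for a single injective system $I$.

Choose an $\omega_1$-complete ultrafilter $\mathcal U$ on $\PP$ containing all sets $\{q\mid q\geq p\}$. The diagonal embedding of $I$ into the system $(I_p^\PP/\mathcal U)_p$ has a retraction $r$. For $x=(x_q)_q\in N_p^\PP$ and $j\in J$, put
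\[\rho_p(x)_j=r_p\bigl((x_{q,j})_q/\mathcal U\bigr).\]
By $\omega_1$-completeness, the support of $x_q$ has the same size $m$ for almost all $q$. Hence $\rho_p(x)_j\neq0$ for at most $m$ indices $j$. We obtain homomorphisms $\rho_p\colon N_p^\PP/\mathcal U\to N_p$ which commute with the transition maps and fix constants. For an $n$-cocycle $c$ with $n>0$, define
\[b(p_0,\dots,p_{n-1})=\rho_{p_0}\bigl((c(p_0,\dots,p_{n-1},q))_{q\geq p_{n-1}}\bigr).\]
Applying $\rho_{p_0}$ to the identities $(dc)(p_0,\dots,p_n,q)=0$ gives $db=(-1)^nc$.
\end{proof}

Fix an infinite cardinal $\mu\geq|k|$ with $\mu^\delta=\mu$, and put
\[U=k^{(\mu)},\qquad E=\End_k(U).\]
Then $|U|=\mu$, the $E$-module $U$ is simple, and $E\cong U^\mu$. For a set $p$ of cardinality at most $\mu$, the module $U^p$ is therefore a direct summand of $E$, and $\Hom_E(U^p,U)=k^{(p)}$ has the projections as a basis.

Let $\mathcal F$ be a filter on a set $I$. For $S\subseteq I$ and $\xi\in\Ext^n_E(U^I/\mathcal F,U)$, write $\xi_S$ for the pullback of $\xi$ along multiplication by the characteristic function of $S$.

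\begin{proposition}\label{p:los}
Let $\mathcal F$ be $\mu^+$-complete, let $X=U^I/\mathcal F$ and let $n\geq0$.
\begin{enumerate}
\item The functor $\Ext^n_E(X,-)$ commutes with direct sums.
\item If $0\neq\xi\in\Ext^n_E(X,U)$, then there are $\mu^+$-complete ultrafilters $\mathcal U_1,\dots,\mathcal U_m$ extending $\mathcal F$, with $m\geq1$, such that $\xi=\xi_S$ for all $S\in\mathcal U_1\cap\dots\cap\mathcal U_m$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $I$ in any way as a disjoint union of sets $I_j$, $j<\mu$. Let $\PP$ consist of all partitions $p$ of a member of $\mathcal F$ into at most $\mu$ pieces, each contained in some $I_j$. Put $p\le q$ if every piece of $q$ lies in a piece of $p$. This poset is $\delta$-directed because $\mu^\delta=\mu$, and $X=\varinjlim_pU^p$ because $|U|=\mu$. The modules $U^p$ are finitely generated and projective, so (1) follows from \eqref{e:lim} and Lemma~\ref{l:sums}.

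Moreover, $\Ext^n_E(X,U)=\varprojlim^nk^{(p)}$. This system is the direct sum, over $j<\mu$, of the subsystems spanned by the pieces inside $I_j$. By Lemma~\ref{l:sums}, only finitely many $\xi_{I_j}$ are nonzero and their sum is $\xi$.

The decomposition of $I$ was arbitrary. It follows that $\mathcal J=\{S\mid\xi_S=0\}$ is a proper $\mu^+$-complete ideal, and that there is no infinite family of disjoint sets outside $\mathcal J$. So the Boolean algebra $\mathcal P(I)/\mathcal J$ is finite. Its atoms determine $\mu^+$-complete ultrafilters $\mathcal U_1,\dots,\mathcal U_m$ whose intersection is $\{S\mid I\setminus S\in\mathcal J\}$. This intersection contains $\mathcal F$, which proves (2).
\end{proof}

For a vector space $W$, consider the $E$-module $D(W)=\Hom_k(W,U)$. The degree zero part of the next result is a linear form of Isbell's theorem on adequate subcategories \cite{Isbell}.

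\begin{corollary}\label{c:dual}
Assume that no measurable cardinal exceeds $\mu$. Then, for every vector space $W$ and set $J$, evaluation gives an isomorphism $W^{(J)}\cong\Hom_E(D(W),U^{(J)})$, and $\Ext^n_E(D(W),U^{(J)})=0$ for $n>0$.
\end{corollary}

\begin{proof}
We have $D(W)=U^I$ for a basis $I$ of $W$. Apply Proposition~\ref{p:los} with $\mathcal F=\{I\}$. By (1), we may assume $|J|=1$. The ultrafilters in (2) are principal, so every class is pulled back from the projective module $U^S$ for some finite $S\subseteq I$.
\end{proof}

\section{A simple module without a Gorenstein projective precover}

We keep the notation of Section~\ref{s:powers} and assume that no measurable cardinal exceeds $\mu$. We are going to encode linear maps $W^{**}\to W$ as $B$-null modules. Such a structure can be generated by one vector and still be arbitrarily large, whereas a precover would bound its size. The model for this argument is the consequence of Lambek's lemma \cite{Lambek} that a functor without fixed points has no initial algebra.

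The space $U^*$ is a projective right $E$-module, being isomorphic to $e_0E$ for an idempotent $e_0$ of rank one. Hence $U^{**}$ is an injective left $E$-module, with $\Hom_E(Y,U^{**})\cong(U^*\otimes_EY)^*$. Composition gives $U^*\otimes_ED(W)\cong W^*$, and so
\begin{equation}\label{e:bidual}
W^{**}\cong\Hom_E(D(W),U^{**}),\qquad w\longmapsto\bigl(\psi\mapsto\psi^{**}(w)\bigr).
\end{equation}
Let $\iota\colon U\to U^{**}$ be the canonical map, which is $E$-linear.

Put $N=D(U^{**})$. This is an $E$-bimodule, with right action $\varphi\cdot s=\varphi\circ s^{**}$. By Corollary~\ref{c:dual}, $\Hom_E(N,U^{(J)})\cong(U^{**})^{(J)}$ as left $E$-modules. Let
\[A=\begin{pmatrix}E&0\\N\oplus E&E\end{pmatrix}.\]
An $A$-module is a quadruple $(Y,Z,f,g)$, where $f\colon N\otimes_EY\to Z$ and $g\colon Y\to Z$ are maps of $E$-modules. If it is projective, then $Y$ is projective, $Z$ is a summand of a sum of copies of $N\oplus E$, and $f$ is a split monomorphism. Put
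\[B=(U,U,0,1_U),\qquad M=(U,0,0,0).\]
The module $M$ is simple. A morphism $(Y,Z,f,g)\to B^{(J)}$ amounts to a map $h\colon Z\to U^{(J)}$ with $hf=0$. Thus every complex $Q=(Y,Z,f,g)$ of projective $A$-modules gives a short exact sequence of complexes
\begin{equation}\label{e:ses}
0\to\Hom_A(Q,B^{(J)})\to\Hom_E(Z,U^{(J)})\xrightarrow{f^*}\Hom_E(Y,(U^{**})^{(J)})\to0.
\end{equation}
Define
\[S(Q)=H^0(U^*\otimes_EY),\qquad\text{so that}\qquad S(Q)^*=H^0\Hom_E(Y,U^{**}).\]
If $\Hom_A(Q,B)$ is exact, then $f^*$ is a quasi-isomorphism for $|J|=1$. We can then define an endomorphism $\Theta_Q$ of $S(Q)^*$ as the composite
\[S(Q)^*\xrightarrow{(f^*)^{-1}}H^0\Hom_E(Z,U)\xrightarrow{g^*}H^0\Hom_E(Y,U)\xrightarrow{\iota_*}S(Q)^*.\]
It is natural with respect to chain maps between such complexes.

\begin{lemma}\label{l:realize}
Let $a\colon W^{**}\to W$ be a linear map, and let $X_a$ be the $A$-module
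\[\bigl(D(W),\ D(W^{**}),\ \varphi\otimes\psi\mapsto\varphi\circ\psi^{**},\ \psi\mapsto\psi\circ a\bigr).\]
Then $X_a$ is $B$-null. If $P$ is a projective resolution of $X_a$, then $S(P)=W^*$, and $\Theta_P$ is $a$ followed by the inclusion $W\subseteq W^{**}$.
\end{lemma}

\begin{proof}
Write $P=(Y,Z,f,g)$ and consider \eqref{e:ses}. By Corollary~\ref{c:dual}, $Z$ is a resolution of $D(W^{**})$ by modules that are acyclic for $\Hom_E(-,U^{(J)})$. By the same corollary, the cohomology of the middle term is $(W^{**})^{(J)}$, concentrated in degree $0$.

The complex $Y$ is a projective resolution of $D(W)$. By Proposition~\ref{p:los}(1), the injectivity of $U^{**}$ and \eqref{e:bidual}, the right-hand term has the same cohomology. The map $f^*$ sends evaluation at $w\in W^{**}$ to $\psi\mapsto\psi^{**}(w)$, so it induces the identity of $(W^{**})^{(J)}$. Hence $X_a$ is $B$-null.

Finally, $g^*$ sends evaluation at $w$ to evaluation at $a(w)$, and $\iota\psi(a(w))=\psi^{**}(a(w))$. This gives the formula for $\Theta_P$.
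\end{proof}

\begin{proposition}\label{p:core}
For these $A$, $B$ and $M$, no chain map $\pi\colon Q\to M$ satisfies conditions \textup{(a)} and \textup{(b)} of Proposition~\ref{p:transfer}.
\end{proposition}

\begin{proof}
Suppose that $\pi$ does. Choose an infinite cardinal $\kappa>\dim S(Q)^*$, and let $W$ have basis $(v_\alpha\mid\alpha<\kappa)$, so that $W^*=k^\kappa$.

For $0<\alpha<\kappa$, choose a functional $w_\alpha\in W^{**}$ which factors through the restriction $k^\kappa\to k^\alpha$, but not through $k^\kappa\to k^\beta$ for any $\beta<\alpha$. For $\alpha=\beta+1$, take $v_\beta$. For limit $\alpha$, use a nonzero functional on $k^\alpha$ that vanishes on all elements of bounded support. The $w_\alpha$ are linearly independent, so there is a linear map $a\colon W^{**}\to W$ with
\[a(w_\alpha)=v_\alpha\qquad(0<\alpha<\kappa).\]

Let $P$ be a projective resolution of $X_a$. Evaluation at $v_0$ defines a map $X_a\to M$, and hence a chain map $p\colon P\to M$. By (b), $p$ is homotopic to $\pi u$ for some $u\colon P\to Q$. Let $L\subseteq W^{**}$ be the image of $S(u)^*\colon S(Q)^*\to S(P)^*$. It has three properties:
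\begin{enumerate}
\item[(i)] $v_0\in L$, since $v_0=\iota_*[p]=S(u)^*(\iota_*[\pi])$;
\item[(ii)] $a(L)\subseteq L$, by Lemma~\ref{l:realize} and the naturality of $\Theta$;
\item[(iii)] $L$ is the annihilator of $K=\Ker S(u)\subseteq k^\kappa$.
\end{enumerate}
Let $0<\alpha<\kappa$ and suppose that $v_\beta\in L$ for all $\beta<\alpha$. By (iii), every element of $K$ restricts to zero in $k^\alpha$. Hence $w_\alpha\in L$, again by (iii), and $v_\alpha\in L$ by (ii). By (i) and induction, $W\subseteq L$. This contradicts $\dim L\le\dim S(Q)^*<\kappa$.
\end{proof}

\begin{theorem}\label{t:main}
Assume that there is an $\mathcal L_{\omega_1\omega}$-compact cardinal and that the measurable cardinals form a set. Then for every field $k$ there are a $k$-algebra $R$ and a simple $R$-module which has neither a Gorenstein projective nor a Ding projective precover. In particular, $\GP$ is not complete over $R$.
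\end{theorem}

\begin{proof}
Let $\delta$ be $\mathcal L_{\omega_1\omega}$-compact. Take $\mu=2^\nu$, where $\nu$ exceeds $\delta$, $|k|$ and all measurable cardinals. With $A$, $B$ and $M$ as above, let $R=R(A,B)$ and combine Propositions~\ref{p:transfer} and~\ref{p:core}.
\end{proof}

Under Vop\v enka's principle, every localizing subcategory of the derived category of a ring is coreflective \cite{CGR}. In contrast, we have the following.

\begin{corollary}\label{c:bousfield}
Under the hypotheses of Theorem~\ref{t:main}, there are a ring $A$ and a module $B$ such that $\{X\mid\mathbf R\!\Hom_A(X,B)=0\}$ is not coreflective in the derived category of $A$.
\end{corollary}

\begin{proof}
A coreflection of $M$, represented by a K-projective complex of projective modules, would contradict Proposition~\ref{p:core}.
\end{proof}

\section{Completeness below a subtle cardinal}

In this section we construct special precovers without using deconstructibility. The method is a transfinite tower in the style of Dror and Dwyer \cite{DD}, and the work lies in showing that the tower stops.

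Let $R$ be any ring, $\rho=|R|+\aleph_0$, and let $\mathcal E$ be the class of exact complexes of projective modules. Given $T\in\mathcal E$, decompose its terms into countably generated summands by Kaplansky's theorem. Call a subcomplex \emph{good} if it is exact and its terms are sums of some of these summands. Unions of chains of good subcomplexes are good. Closing off in $\omega$ steps shows that every set $Z$ of elements lies in a good subcomplex of cardinality at most $|Z|+\rho$.

Call a chain map $q$ \emph{admissible} if $\Hom_R(X,q)$ is a surjective quasi-isomorphism for every totally acyclic $X$. Equivalently, $q$ is onto and $\Hom_R(X,\Ker q)$ is exact for all such $X$. Admissibility is the right lifting property with respect to the inclusions $X\to\Cone(1_X)$. It is therefore preserved by composition, by fibre products over a common target, and by limits of continuous well-ordered towers.

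\begin{lemma}\label{l:replace}
For every complex $Y$ there is an admissible map $q\colon T\to Y$ such that $T\in\mathcal E$, $|T|\le|Y|^\rho$, and $\Hom_R(C,\Ker q)$ is exact for all $C\in\mathcal E$.
\end{lemma}

\begin{proof}
Apply the small object argument, with $\rho^+$ steps, to $0\to Y$ and the maps $C\to\Cone(1_C)$ where $C\in\mathcal E$ and $|C|\le\rho$. This gives a surjection $q\colon T\to Y$, with $T\in\mathcal E$ of the stated size, such that $\Hom_R(C,\Ker q)$ is exact for these $C$. Using good subcomplexes, every member of $\mathcal E$ is a transfinite extension of such complexes. Now apply the Eklof Lemma.
\end{proof}

\begin{proposition}\label{p:local}
Let $\kappa>\rho$ be weakly compact and assume $\square_\kappa$. Put $\lambda=\kappa^+$, and let $T\in\mathcal E$ have cardinality at most $\lambda$. Suppose that every chain map $T\to L[n]$, with $n\in\mathbb Z$, $L\in\GProj^\perp$ and $|L|\le2^\lambda$, is null-homotopic on each good subcomplex of cardinality $<\kappa$. Then $T$ is totally acyclic.
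\end{proposition}

\begin{proof}
Write $T$ as the union of a continuous chain $(T_\alpha\mid\alpha<\lambda)$ of good subcomplexes of cardinality at most $\kappa$. Say that a subcomplex $C\subseteq T_\beta$ \emph{dies in $T_\beta$} if every chain map from $T_\beta$ to a shift of a free module is null-homotopic on $C$. It is enough to test the free module $F=R^{(\kappa)}$.

\smallskip
\emph{Step 1: every good $C$ with $|C|<\kappa$ dies in some $T_\beta$.} Suppose not. We may assume that $C\subseteq T_0$. One shift serves for unboundedly many $\beta$, hence by restriction for all $\beta$. After shifting $T$, we thus have chain maps $h_\beta\colon T_\beta\to F$, none of them null-homotopic on $C$. Extend each $h_\beta$ to a homomorphism $T^0\to F$.

For $\alpha\le\lambda$, let $\Pi_\alpha$ and $\Sigma_\alpha$ be the product and the direct sum of copies of $F^{(\lambda)}$ indexed by the ordinals $\beta<\alpha$. Restriction defines an exact sequence
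\[0\to\Pi_\lambda/\Sigma_\lambda\to\prod_{\alpha<\lambda}\Pi_\alpha/\Sigma_\alpha\to L\to0.\]
Then $|L|\le2^\lambda$, and $L\in\GProj^\perp$ by (G1). Let $i_\xi\colon F\to F^{(\lambda)}$, $\xi<\lambda$, be the coordinate embeddings. Take functions $f_\alpha\colon\alpha\to\lambda$ as in Lemma~\ref{l:coherent} and put
\[u_\alpha=(i_{f_\alpha(\beta)}h_\beta)_{\beta<\alpha}\colon T^0\to\Pi_\alpha.\]
These maps induce $u\colon T^0\to L$. If $x\in T_\gamma^{-1}$, then $h_\beta(dx)=0$ for $\beta\geq\gamma$. Extend $u_\gamma(dx)$ by zero to an element of $\Pi_\lambda$. By the coherence of the $f_\alpha$, its restriction to any $\alpha$ agrees with $u_\alpha(dx)$ modulo $\Sigma_\alpha$. So $ud=0$, and $u$ is a chain map.

By hypothesis, $u=sd$ on $C^0$ for some $s\colon C^1\to L$. Since $C^1$ and $C^0$ are projective, there are maps $s_\alpha\colon C^1\to\Pi_\alpha$ and $g=(g_\beta)\colon C^0\to\Pi_\lambda$ such that $u_\alpha-s_\alpha d-(g_\beta)_{\beta<\alpha}$ sends $C^0$ into $\Sigma_\alpha$. Hence there are sets $Z_\alpha\subseteq\alpha$ of cardinality $<\kappa$ such that
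\[i_{f_\alpha(\beta)}h_\beta-g_\beta\quad\text{factors through }d\colon C^0\to C^1\qquad(\beta\in\alpha\setminus Z_\alpha).\]
If $\beta<\alpha<\alpha'$ and $\beta\notin Z_\alpha\cup Z_{\alpha'}$, it follows that $f_\alpha(\beta)=f_{\alpha'}(\beta)$. Otherwise, subtracting and projecting to one coordinate would make $h_\beta$ null-homotopic on $C$.

For $\alpha$ of cofinality $\kappa$, the set $Z_\alpha$ is bounded in $\alpha$. By Fodor's lemma, there is $\beta_0<\lambda$ such that $Z_\alpha\subseteq\beta_0$ for unboundedly many $\alpha$. The corresponding $f_\alpha$ agree from $\beta_0$ on. Together with $f_{\beta_0}$, they define a function on $\lambda$ whose restriction to each $\alpha$ differs from $f_\alpha$ at finitely many places. This contradicts Lemma~\ref{l:coherent}.

\smallskip
\emph{Step 2: every $T_\alpha$ dies in some $T_\beta$.} Write $T_\alpha$ as the union of a chain $(C_\gamma\mid\gamma<\kappa)$ of good subcomplexes of cardinality $<\kappa$. By Step~1, they all die in a single $T_\beta$. Let $h\colon T_\beta\to F$ be a chain map; shifts of $F$ are treated alike. Choose $s_\gamma\colon T_\alpha^1\to F$ with $h=s_\gamma d$ on $C^0_\gamma$.

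By weak compactness, there is a $\kappa$-complete filter on $\kappa$ which contains the final segments and decides each of the at most $\kappa$ sets
\[\{\gamma\mid s_\gamma(x)_j=r\},\qquad\{\gamma\mid\text{the support of $s_\gamma(x)$ has size }m\},\]
where $x\in T_\alpha^1$, $j<\kappa$, $r\in R$ and $m<\omega$. As $|R|<\kappa$, the coordinate $s_\gamma(x)_j$ takes one value $s(x)_j$ for almost all $\gamma$. The size of the support of $s_\gamma(x)$ is also almost constant, so $s(x)$ has finite support. Thus $s\colon T^1_\alpha\to F$ is a homomorphism, and $h=sd$ on $T_\alpha^0$.

\smallskip
\emph{Step 3.} Passing to a closed unbounded set of indices, assume that each $T_\alpha$ dies in $T_{\alpha+1}$. Put $T_\lambda=T$ and let $F'$ be free. The complexes $H_\alpha=\Hom_R(T_\alpha,F')$ form a continuous tower of surjections, and each $H_{\alpha+1}\to H_\alpha$ is zero on cohomology. By the Milnor sequence, every $H_{\alpha+\omega}$ is exact. The limit of a continuous tower of surjections of exact complexes is exact. So, by induction, $H_\alpha$ is exact for all limit $\alpha\le\lambda$.
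\end{proof}

An inaccessible cardinal $\sigma$ is \emph{subtle} if, for every closed unbounded $\Gamma\subseteq\sigma$ and all sets $A_\alpha\subseteq V_\alpha$ ($\alpha\in\Gamma$), there are $\alpha<\beta$ in $\Gamma$ with $A_\alpha=A_\beta\cap V_\alpha$. By coding, this is equivalent to the usual definition with $A_\alpha\subseteq\alpha$. Measurable cardinals are subtle, and subtle cardinals remain subtle in $L$.

\begin{theorem}\label{t:subtle}
Let $\sigma$ be subtle, and assume that $2^\kappa=\kappa^+$ and $\square_\kappa$ hold for every weakly compact $\kappa<\sigma$. If $|R|<\sigma$, then every $R$-module $M$ of cardinality $<\sigma$ has a special Gorenstein projective precover of cardinality $<\sigma$.
\end{theorem}

\begin{proof}
We may assume that $R,M\in V_\sigma$. Build a continuous tower $(Y_\alpha\mid\alpha<\sigma)$ of admissible maps with $Y_\alpha\in V_\sigma$ as follows. Put $Y_0=M$. Let $Y_{\alpha+1}$ be the fibre product over $Y_\alpha$ of a representative set of all admissible maps $Y'\to Y_\alpha$ with $|Y'|\le\beth_\omega(|\alpha|)$. Let $\Gamma$ be the closed unbounded set of those $\alpha>\rho$ for which $|V_\alpha|=\alpha$ and $V_\alpha$ contains $R$ and all $Y_\gamma$ with $\gamma<\alpha$.

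We claim that there is a weakly compact $\kappa\in\Gamma$ such that every chain map $C\to Y_\kappa$ with $|C|<\kappa$ lifts to $Y_{\kappa+1}$. Otherwise choose, for each $\alpha\in\Gamma$, an element $t_\alpha\in V_\alpha$ and a set $Z_\alpha\subseteq V_\alpha$ in the following way.
\begin{itemize}
\item If $\alpha$ is singular, then $t_\alpha=(0,\cf\alpha)$ and $Z_\alpha$ is a cofinal map $\cf\alpha\to\alpha$.
\item If $\alpha$ is inaccessible but not weakly compact, then $t_\alpha=(1,0)$ and $Z_\alpha$ is a subtree of ${}^{<\alpha}2$ of height $\alpha$ with no cofinal branch.
\item If $\alpha$ is weakly compact, take $C\in V_\alpha$ and a map $C\to Y_\alpha$ which does not lift. Then $t_\alpha=(2,C)$ and $Z_\alpha$ is the sequence of its components $C\to Y_\gamma$, $\gamma<\alpha$.
\end{itemize}
Subtlety gives $\alpha<\beta$ with $t_\alpha=t_\beta$ and $Z_\alpha=Z_\beta\cap V_\alpha$. In the first case, one map is cofinal in both $\alpha$ and $\beta$. In the second, a node of $Z_\beta$ at level $\alpha$ gives a cofinal branch of $Z_\alpha$. In the third, $C\to Y_\beta\to Y_{\alpha+1}$ lifts the map chosen at $\alpha$. Each case is impossible, and the claim follows.

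We have $|Y_\kappa|\le2^\kappa=\kappa^+$. So Lemma~\ref{l:replace} provides $q\colon T\to Y_\kappa$ with $|T|\le\kappa^+$. Let $u\colon T\to L[n]$ and $i\colon C\subseteq T$ be as in the hypothesis of Proposition~\ref{p:local}. The projection $T'=\Cone(u)[-1]\to T$ is admissible by (G1), so $Y_{\kappa+1}\to Y_\kappa$ factors through $T'\to T\to Y_\kappa$. By the claim, $qi$ lifts to $T'$. This gives $i'\colon C\to T$ such that $qi'=qi$ and $ui'$ is null-homotopic. The map $i-i'$ takes values in $\Ker q$, so it is null-homotopic. Hence so is $ui$. By Proposition~\ref{p:local}, $T$ is totally acyclic.

The composite $T\to Y_\kappa\to M$ is admissible. By (G2), so is the induced map $\Cok(T)\to M$. By (G1), it is a special Gorenstein projective precover.
\end{proof}

\begin{corollary}\label{c:indep}
Consider the statement ``$\GP$ is complete over every ring''.
\begin{enumerate}
\item It is consistent with $\mathrm{ZFC}+V=L$, if a subtle cardinal is consistent with ZFC.
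\item It is independent of ZFC, if an $\mathcal L_{\omega_1\omega}$-compact cardinal is consistent with ZFC.
\end{enumerate}
The same holds for the statement ``$\GProj$ is precovering over every ring''.
\end{corollary}

\begin{proof}
(1) Work in $L$, where GCH and all $\square_\kappa$ hold, and let $\sigma$ be subtle. Total acyclicity of a complex $T$ can be tested on the free module of rank $|T|$, so it is absolute for the model $V_\sigma$. By Theorem~\ref{t:subtle}, the statement holds in $V_\sigma$.

(2) Let $\delta$ be $\mathcal L_{\omega_1\omega}$-compact. Then a measurable cardinal exists, so (1) applies. If no measurable cardinal exceeds $\delta$, the hypotheses of Theorem~\ref{t:main} hold. Otherwise they hold in $V_\kappa$, where $\kappa$ is the least measurable cardinal above $\delta$.
\end{proof}

\section{Deconstructibility of the class of Gorenstein projective modules}

We now examine which set-theoretic assumptions are needed for deconstructibility. Both theorems of this section rest on the following observation.

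\begin{lemma}\label{l:nondec}
Let $B$ be a module over a $k$-algebra $A$. Suppose that, for arbitrarily large regular $\kappa$, some $B$-null module has a nonzero map to a reduced power $B^I/\mathcal F$ with $\mathcal F$ a $\kappa$-complete filter. Then, over $R(A,B)$, there is no set $\mathcal S$ with $\GProj^\perp=\mathcal S^\perp$. In particular, $\GProj$ is not deconstructible.
\end{lemma}

\begin{proof}
If there were such a set, $\GProj^\perp$ would be closed under $\kappa$-directed colimits for all large $\kappa$. By Lemma~\ref{l:transfer}(1), it would contain $L=B^I/\mathcal F=\varinjlim_{S\in\mathcal F}B^S$. Let $P$ be a projective resolution of a $B$-null module with a nonzero map to $L$. Then $\Hom_A(P,L)$ is not exact. But it is a direct summand of $\Hom_R(\widetilde P,L)$, which is exact by Lemma~\ref{l:transfer}(2) and (G1).
\end{proof}

\begin{theorem}\label{t:converse}
Assume that there is an $\mathcal L_{\omega_1\omega}$-compact cardinal $\delta$. Then $\GProj$ is deconstructible over every ring if and only if $(*)$ holds.
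\end{theorem}

\begin{proof}
Sufficiency is \cite[Corollary~5.5]{CS}. Suppose that $(*)$ fails. Take $k=\mathbb F_2$ and an infinite $\mu=\mu^\delta$ so large that there is no $\mathcal L_{\mu^+\omega}$-compact cardinal. For each regular $\kappa>\mu$, some $\kappa$-complete filter $\mathcal F$, on a set $I$, has no extension to a $\mu^+$-complete ultrafilter. By Proposition~\ref{p:los}, the nonzero $E$-module $U^I/\mathcal F$ is $U$-null. Apply Lemma~\ref{l:nondec} to its identity map.
\end{proof}

Without large cardinals, Lemma~\ref{l:sums} is not available. We make the Ext groups vanish one degree at a time instead.

Let $k=\mathbb F_2$, $\theta_0=\omega$ and $\theta_{n+1}=(2^{2^{\theta_n}})^+$. For $\alpha<\theta_n$, let $A_{n,\alpha}$ be the ring of functions $\{0,1\}^{\theta_n}\to k$ that depend only on the coordinates below $\alpha$. For the rest of the section, put
\[A_n=\bigcup_{\alpha<\theta_n}A_{n,\alpha},\qquad A=\bigotimes_{n<\omega}A_n\quad(\text{over }k).\]
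Unadorned $\otimes$, $\Hom$ and $\Ext$ of $A$-modules are taken over $A$. The ring $A$ is Boolean, so all its modules are flat. Thus there is a spectral sequence $\Ext^p(Y,\Ext^q(X,F))\Rightarrow\Ext^{p+q}(X\otimes Y,F)$. If $\Ext^i(X,F)=0$ for $i<n$, it gives
\begin{equation}\label{e:edge}
\begin{aligned}
\Ext^i(X\otimes Y,F)&=0\qquad(i<n),\\
\Ext^n(X\otimes Y,F)&\cong\Hom(Y,\Ext^n(X,F)).
\end{aligned}
\end{equation}

A \emph{pointed module} is a module $G$ with a distinguished element $c$. The tensor product of a family of pointed modules is the direct limit of the finite tensor products along the maps $x\mapsto x\otimes c$. An element $y$ of a module $H$ \emph{extends to $G$} if some map $G\to H$ sends $c$ to $y$. We say that $G$ \emph{kills} $H$ if only $0$ extends to $G$. In this case $\Hom(G^{\otimes\omega},H)=0$, since every map $G^{\otimes m}\otimes G\to H$ vanishes on $G^{\otimes m}\otimes c$.

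For $\alpha\le\beta<\theta_n$, let $e_{\alpha\beta}\in A_n$ be the characteristic function of the set of sequences which vanish on $[\alpha,\beta)$ and have value $1$ at $\beta$. Let $t_\beta\in k$ be the parity of the ordinal $\beta$. Define the pointed $A$-module $C_n$ by generators $c$ and $z_\alpha$ ($\alpha<\theta_n$) and relations
\[e_{\alpha\beta}(z_\alpha-t_\beta c)=0\qquad(\alpha\le\beta<\theta_n).\]
Put $C=\bigotimes_{n<\omega}C_n^{\otimes\omega}$. The next lemma imitates Chen's vanishing theorem for the cohomology of large locally finite abelian groups; see \cite{KT}.

\begin{lemma}\label{l:C}
The module $C$ is $A$-null.
\end{lemma}

\begin{proof}
Let $F=A^{(J)}$ and $Y_n=\bigotimes_{m<n}C_m^{\otimes\omega}$. By \eqref{e:edge}, it suffices to prove that $\Ext^i(Y_n,F)=0$ for all $i<n$. By induction and \eqref{e:edge}, this follows once we know that $C_n$ kills $H=\Ext^n(Y_n,F)$.

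The module $Y_n$ is induced from a module $Y'$ over $A'=\bigotimes_{m<n}A_m$, where $|A'|,|Y'|<\theta_n$. So, as an $A_n$-module, $H=\Psi(A_n)$ for the functor on vector spaces
\[\Psi(V)=\Ext^n_{A'}\Bigl(Y',\bigl(V\otimes_k\textstyle\bigotimes_{m\neq n}A_m\bigr)^{(J)}\Bigr).\]
This functor is additive, hence exact, and it commutes with $\theta_n$-directed colimits. Thus $H=\bigcup_\alpha\Psi(A_{n,\alpha})$.

Let $h\colon C_n\to H$. Choose $\alpha$ with $h(c)\in\Psi(A_{n,\alpha})$, and an even $\beta\geq\alpha$ with $h(z_\alpha)\in\Psi(A_{n,\beta})$. The maps $A_{n,\beta}\to A_n$ given by multiplication by $e_{\alpha\beta}$ and by $e_{\alpha,\beta+1}$ have the same kernel, and they are injective on $A_{n,\alpha}$. Both properties are preserved by $\Psi$. From $e_{\alpha\beta}h(z_\alpha)=0$ we therefore get $e_{\alpha,\beta+1}h(c)=e_{\alpha,\beta+1}h(z_\alpha)=0$, and so $h(c)=0$.
\end{proof}

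Let $\kappa$ be regular and uncountable. Call a pointed module \emph{$\kappa$-split} if it has a map sending $c$ to $1\in A^I/\mathcal F$ for some $\kappa$-complete filter $\mathcal F$. By \cite[Lemma~4.4]{CS}, this holds if the module has a presentation in which any fewer than $\kappa$ relations can be solved in $A$ with $c=1$. Arbitrary tensor products of $\kappa$-split modules are $\kappa$-split. To see this, take the filter on $\prod I_j$ generated by the sets $\prod S_j$ with $S_j\in\mathcal F_j$, and multiply the given maps in the resulting reduced power.

The first half of the next proof adapts the classical construction of almost free groups with trivial dual; see \cite{EM}.

\begin{lemma}\label{l:kill}
\emph{(}$0^\sharp$ does not exist\emph{)} Let $H$ be an $A$-module.
\begin{enumerate}
\item For each $n$ there is a $\kappa$-split $G$ such that every element of $H$ which extends to $G$ also extends to $C_n$.
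\item If $\Hom(C,H)=0$, then some $\kappa$-split module kills $H$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Take $\lambda>\kappa+|H|$ and $(\eta_\tau\mid\tau\in S)$ as in Lemma~\ref{l:ladders}, for $\theta=\theta_n$. Let $G$ have generators $c$, $x_\gamma$ ($\gamma<\lambda$) and $z_{\tau\alpha}$ ($\tau\in S$, $\alpha<\theta_n$), and relations
\[e_{\alpha\beta}(z_{\tau\alpha}-t_\beta c-x_{\eta_\tau(\beta)})=0\qquad(\tau\in S,\ \alpha\le\beta<\theta_n).\]
Given $h\colon G\to H$, the function $\gamma\mapsto h(x_\gamma)$ has a constant value $x$ on the range of some $\eta_\tau$. Then $c\mapsto h(c)$ and $z_\alpha\mapsto h(z_{\tau\alpha})-x$ define a map $C_n\to H$.

Now consider fewer than $\kappa$ indices $\tau$. Choose $\beta_\tau<\theta_n$ so that the sets $\{\eta_\tau(\beta)\mid\beta\geq\beta_\tau\}$ are pairwise disjoint. Put $c=1$ and $x_{\eta_\tau(\beta)}=-t_\beta$ for $\beta\geq\beta_\tau$, and let all other $x_\gamma$ be $0$. The relations for these $\tau$ are solved by the pointwise sums
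\[z_{\tau\alpha}=\sum_{\alpha\le\beta<\beta_\tau}(t_\beta+x_{\eta_\tau(\beta)})e_{\alpha\beta}\in A_{n,\beta_\tau},\]
whose terms have disjoint supports. Hence $G$ is $\kappa$-split.

(2) Call a map $Y\to H$ \emph{persistent} if it factors through $Y\to Y\otimes G$ for every $\kappa$-split $G$. For each $Y$, a single $\kappa$-split module $G_Y$ tests persistence: take the tensor product of one witness for each non-persistent map.

We show that a persistent $\varphi\colon Y\to H$ has a persistent extension to $Y\otimes C_n$. Put $G'=G_{Y\otimes C_n}$, and let $G$ be given by (1) for the module $\Hom(Y\otimes G',H)$. The map $\varphi$ extends to $Y\otimes G'\otimes G$, and hence to $Y\otimes G'\otimes C_n$. The induced map on $Y\otimes C_n$ is persistent by the choice of $G'$.

Iterating along a sequence in which each $C_n$ occurs infinitely often, we extend any persistent map $A\to H$ to $C$. So every such map is zero, which means that $G_A$ kills $H$.
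\end{proof}

\begin{theorem}\label{t:sharp}
\emph{(}$0^\sharp$ does not exist\emph{)} Over the ring $R(A,A)$, the cotorsion pair $\GP$ is not generated by a set, and $\GProj$ is not deconstructible.
\end{theorem}

\begin{proof}
Fix a regular uncountable $\kappa$. Starting from $X_0=A$, we construct $\kappa$-split modules $X_n$ such that $\Ext^i(X_n,A^{(J)})=0$ for all $i<n$ and all $J$.

Given $X_n$, put $H_J=\Ext^n(X_n,A^{(J)})$. By \eqref{e:edge}, $\Hom(C,H_J)\cong\Ext^n(X_n\otimes C,A^{(J)})$. This group is zero by Lemma~\ref{l:C} and \eqref{e:edge} with the factors exchanged. Let $J_0$ have cardinality $|A|+|X_n|$. Every element of $H_J$ comes from a direct summand of $A^{(J)}$ which is free of rank at most $|J_0|$, so $H_J$ embeds in a power of $H_{J_0}$. Lemma~\ref{l:kill} gives a $\kappa$-split $G_n$ which kills $H_{J_0}$, and hence kills every $H_J$. By \eqref{e:edge}, $X_{n+1}=X_n\otimes G_n^{\otimes\omega}$ is as required.

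The module $X=\bigotimes_nG_n^{\otimes\omega}$ has each $X_n$ as a tensor factor, so it is $A$-null by \eqref{e:edge}. It is also $\kappa$-split, and Lemma~\ref{l:nondec} applies.
\end{proof}

In the model of Corollary~\ref{c:indep}(1), the pair $\GP$ over this ring is therefore complete without being generated by a set.

\appendix

\section{Two combinatorial lemmas}

The following facts are well known; compare \cite{Konig} and \cite{EM}. We include proofs of the forms used above. Write $f=^*g$ if two functions differ at only finitely many places.

\begin{lemma}\label{l:coherent}
Assume $\square_\kappa$ and let $\lambda=\kappa^+$. There are functions $f_\alpha\colon\alpha\to\lambda$ \textup($\alpha<\lambda$\textup) such that $f_\alpha\rest\gamma=^*f_\gamma$ for all $\gamma<\alpha$, but no $f\colon\lambda\to\lambda$ satisfies $f\rest\alpha=^*f_\alpha$ for all $\alpha$.
\end{lemma}

\begin{proof}
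Let $(c_\alpha)$ be a $\square_\kappa$-sequence. On some stationary set $S$ of ordinals of cofinality $\omega$, the order type of $c_\alpha$ has a constant value $\zeta$. Delete the first $\zeta+1$ elements from every $c_\alpha$ of larger order type. Then no element of $S$ is a limit point of any $c_\alpha$ below $\alpha$. So we may also replace each $c_\alpha$, $\alpha\in S$, by a cofinal set of order type $\omega$. It remains true that $c_\gamma=c_\alpha\cap\gamma$ for all limit points $\gamma<\alpha$ of $c_\alpha$.

Define $f_\alpha$ recursively, with the extra requirement that $f_\alpha\rest\gamma=f_\gamma$ for these $\gamma$. At successors, extend arbitrarily. If the limit points of $c_\alpha$ are cofinal in $\alpha$, take the union of the corresponding $f_\gamma$. Otherwise let $\gamma_0$ be the largest limit point, or $0$ if there is none, and choose $\gamma_0<\gamma_1<\cdots$ cofinal in $\alpha$. Let $f_\alpha$ agree with $f_{\gamma_0}$ below $\gamma_0$ and with $f_{\gamma_{n+1}}$ on $(\gamma_n,\gamma_{n+1})$, and put $f_\alpha(\gamma_n)=\alpha$ for all $n$.

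Given $f\colon\lambda\to\lambda$, choose $\alpha\in S$ closed under $f$. Then $f_\alpha$ takes the value $\alpha$ infinitely often, while $f\rest\alpha$ never does.
\end{proof}

\begin{lemma}\label{l:ladders}
\emph{(}$0^\sharp$ does not exist\emph{)} Let $\theta$ be an infinite regular cardinal. For arbitrarily large regular $\lambda$ there is a family of injections $\eta_\tau\colon\theta\to\lambda$ \textup($\tau\in S$\textup) such that:
\begin{enumerate}
\item every unbounded subset of $\lambda$ contains the range of some $\eta_\tau$;
\item any fewer than $\lambda$ of the $\eta_\tau$ have pairwise disjoint final segments.
\end{enumerate}
\end{lemma}

\begin{proof}
We begin as in the proof of \cite[Proposition~6.1]{CS}. Let $\nu$ be a singular strong limit cardinal with $\cf\nu>\theta$, and put $\lambda=\nu^+$. The covering theorem gives $2^\nu=\lambda$ and $\square_\nu$. So there is a non-reflecting stationary set $S\subseteq\lambda$ of ordinals of cofinality $\theta$. Since $2^\nu=\lambda$ and $\theta\neq\cf\nu$, Shelah's theorem \cite{Shelah} gives $\diamondsuit(S)$. Choose $\eta_\tau$ strictly increasing and cofinal in $\tau$, with range inside the guess at $\tau$ whenever this guess is unbounded in $\tau$. Then (1) holds.

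For (2), we show by induction on $\gamma<\lambda$ that, for all $\beta<\gamma$, the $\eta_\tau$ with $\tau\in S\cap(\beta,\gamma]$ have disjoint final segments above $\beta$. Only limit $\gamma$ need an argument. Cut $(\beta,\gamma)$ into intervals along a closed unbounded subset of $\gamma$ disjoint from $S$, and apply the inductive hypothesis to each interval. If $\gamma\in S$, then $\eta_\gamma$ has fewer than $\theta$ values below any $\tau<\gamma$. So the segments already chosen can be shortened to avoid its range.
\end{proof}

\end{document}
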